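\documentclass[a4paper,10pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\kk}{\mathbb{K}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\ctg}{T^{\ast}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tL}{\widetilde{L}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\hL}{\widehat{L}}
\newcommand{\hF}{\widehat{F}}
\newcommand{\hJ}{\widehat{J}}
\newcommand{\htop}{h_{\mathrm{top}}}
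\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rank}{rank}

\title{Monotone Lagrangian submanifolds of cotangent bundles\\
and the ellipticity of the base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that if the cotangent bundle of a closed simply connected
manifold $M$ contains a monotone Lagrangian torus with non-zero Floer
homology, then $M$ is rationally elliptic. More generally, if the loop
space homology of a closed manifold $M$ grows exponentially, every
Riemannian metric on a closed monotone Lagrangian submanifold of
$\ctg M$ with non-zero Floer homology has positive topological entropy.
The results hold in characteristic two, and in every characteristic for
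spin manifolds.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Throughout the paper, $M$ is a closed connected Riemannian manifold of
dimension $n\geq 2$. We write $\pi:\ctg M\rightarrow M$ for the
projection, $F_x$ for the fibre over $x$, $\lambda=p\,dq$,
$\omega=d\lambda$ and $r(q,p)=|p|$. We consider a closed connected
Lagrangian submanifold $L$ of $\ctg M$ and the map $f=\pi|_L$.

When $L$ is exact, $f$ is a simple homotopy equivalence (Abouzaid and
Kragh \cite{Ab12,Kr,AK}), although $L$ need not be Hamiltonian isotopic
to the zero section \cite{OAI}. When $L$ is only monotone, it may lie in
a Darboux chart, and then it says nothing about $M$. Gadbled \cite{Ga}
raised the problem of the ``global'' monotone Lagrangian submanifolds.
The basic examples with non-zero Floer homology are:
\begin{enumerate}
\item the zero section and its images by symplectic isotopies;
\item Polterovich's $\sph^1\times\sph^{n-1}\subset\ctg\sph^n$, swept out
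  by the unit sphere of a fibre under the geodesic flow, whose Maslov
  number is $2n-2$ (Albers and Frauenfelder \cite{AF});
\item a family of tori in $\ctg\sph^3$ (Chan, Pomerleano and Ueda
  \cite{CPU});
\item products of these.
\end{enumerate}
Such submanifolds can be disjoint from the zero section, and $f$ can be
null-homotopic. The known restrictions include the following.
\begin{enumerate}
\item (Gadbled \cite{Ga}, after Damian \cite{Da09}) Suppose that $M$
  fibres over the circle, that the Liouville class of $L$ is a
  non-negative multiple of its Maslov class, and that the Maslov number
  is at least $n+1$. Then $\pi_1(L)$ has deficiency at most one and is
  freely indecomposable.
\item (Abouzaid and Diogo \cite{AD}) The compact monotone Fukaya category
  of $\ctg\sph^n$ is split-generated by objects supported on the zero
  section and on Polterovich's submanifolds.
\item (Li \cite{Li}) In a Liouville domain whose first Gutt--Hutchings
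  capacity is finite, a closed aspherical spin Lagrangian submanifold
  bounds a disk of Maslov index two.
\end{enumerate}

We study what remains of the Abouzaid--Kragh theorem for an arbitrary
base and any Maslov number at least two. The answer is an inequality: if
its Floer homology is not zero, $L$ is at least as complex as $M$, in
the sense of the growth of paths. In particular, tori with non-zero Floer
homology can exist only over very special manifolds.

\begin{notn}
\label{notn:conv}
We call $L$ monotone if $\omega=\tau\mu$ on $\pi_2(\ctg M,L)$ for some
$\tau>0$, where $\mu$ is the Maslov index, and if its minimal Maslov
number $N_L$ is at least $2$. We set $N_L=\infty$ when $\mu=0$.

We fix a coefficient field $\kk$. If its characteristic is not $2$, we
assume that $M$ and $L$ are oriented and spin.
\end{notn}

Let $V$ be a local system of $\kk$-vector spaces, of any dimension, on a
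monotone~$L$. The holomorphic disks of Maslov index $2$ through a point,
counted with their holonomies, define an endomorphism of $V$. We only
consider local systems for which it is a scalar $w(V)$. This is automatic
if $V$ has rank one, and $w$ is then called the potential of $L$. It is
also automatic if $N_L\geq 3$. When $w(V)=w(V')$, the Floer homology
$HF(L;V,V')$ of the pair $(L,V)$, $(L,V')$ is defined
\cite{Oh,BC,Da12,Ko}.

\begin{defn}
A monotone Lagrangian submanifold $L$ is essential if $HF(L;V,V')\neq 0$
for some local systems $V$ and $V'$.
\end{defn}

\begin{rems}
\label{rem:ess}
\begin{description}
\item[(i)] An essential submanifold cannot be displaced from itself by a
  Hamiltonian isotopy.
\item[(ii)] A monotone torus is essential if its potential has a critical
  point in $\Hom(\pi_1(L),\kk^\times)$; see \cite{BC}.
\item[(iii)] If $N_L\geq n+1$, then $L$ is essential. This is clear for
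  $N_L=\infty$. Otherwise take $V=\kk$ and $V'=\kk[\pi_1(L)]$. Damian's
  spectral sequence \cite{Da12} starts from the homology of the universal
  cover $\tL$ and has differentials of degrees $kN_L-1\geq n$, $k\geq 1$.
  These vanish because $\tL$ is not compact.
\end{description}
\end{rems}

For $x,y\in M$, let $\beta_{x,y}(l)$ be the dimension of the part of the
homology of the space of paths from $x$ to $y$ which is carried by the
$l$-Lipschitz paths. We say that $M$ has polynomial or exponential growth
when this function does; Section~\ref{sec:growth} gives the precise
definitions. For a compactly supported Hamiltonian
$H:[0,1]\times\ctg M\rightarrow\rr$ with time-one map $\varphi_H$, put
$$b(H)=-\int_0^1\max_L H_t\;dt.$$
Our results come from the following intersection inequality.

\begin{thm}
\label{thm:chords}
Let $L$ be essential. Let $R\geq 1$ be such that $L$ and the support of
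$H$ lie in $\{r<R\}$, and let $l\geq 0$ satisfy $b(H)>8R(l+1)$. Then
$$\#\big(\varphi_H(F_x)\cap F_y\big)\;\geq\;\beta_{x,y}(l)$$
for all $x\neq y$ such that this intersection is transverse.
\end{thm}

The right-hand side depends only on $M$, whereas $H$ may be supported in
an arbitrarily small neighbourhood of $L$. Taking for $\varphi_H$ a
reparametrized geodesic flow of $L$, we obtain:

\begin{thm}
\label{thm:entropy}
Let $L\subset\ctg M$ be essential.
\begin{description}
\item[(i)] If $M$ has exponential growth, then $\varphi_H$ has positive
  topological entropy whenever $b(H)>0$, and so has the geodesic flow of
  every Riemannian metric on $L$.
\item[(ii)] If $L$ has a Riemannian metric whose geodesic flow has
  polynomially growing differential, then $M$ has polynomial growth.
\end{description}
\end{thm}

\begin{thm}
\label{thm:tori}
Assume that $\ctg M$ contains an essential Lagrangian torus. Then:
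\begin{description}
\item[(i)] $\pi_1(M)$ is virtually abelian and $\beta_{x,y}(l)=O(l^n)$.
\item[(ii)] If $\pi_1(M)$ is finite or $\kk$ has characteristic zero, the
  universal cover $\tM$ is rationally elliptic. In particular
  $\dim H_\star(\tM;\qq)\leq 2^n$.
\end{description}
\end{thm}

For instance, there is no essential torus in the cotangent bundle of a
simply connected four-manifold with $b_2\geq 3$, such as a K3 surface.
Theorem~\ref{thm:tori} is a symplectic counterpart of the obstructions to
the integrability of geodesic flows (see \cite{Pa}), with a single torus
in place of a system of first integrals. It should also be compared with
McLean's obstruction \cite{McL} to $\ctg M$ being an affine variety. We
do not claim a converse, and we do not treat non-monotone submanifolds.
The next statement has no Floer-theoretic hypothesis.

\begin{cor}
\label{cor:local}
Assume that $M$ has exponential growth. Let $L\subset\ctg M$ be a
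monotone Lagrangian submanifold which has a metric of zero topological
entropy, for example a product of circles and spheres. Then all the
groups $HF(L;V,V')$ vanish, the degree of $f$ is zero in $\kk$, and
$N_L\leq n$. If $L$ is a torus, its potential has no critical point.
\end{cor}

The bound $N_L\leq n$ is attained in every cotangent bundle by
Polterovich's local examples $(\sph^{n-1}\times\sph^1)/\pm 1$ \cite{Po}
(take $\kk=\zz/2$). It fails in $\ctg\sph^n$ for $n\geq 3$.\\

The proof of Theorem~\ref{thm:chords} has three steps.
\begin{description}
\item[(i)] An essential $L$ has non-trivial Floer complex with a fibre.
  This is a form of the generation by a fibre, due in the exact case to
  Abouzaid \cite{Ab11} (see \cite{FSS} for the decomposition of the
  diagonal, and \cite{RS,AD} for the monotone case). We give a direct
  proof which covers our coefficients.
\item[(ii)] A path $\sigma$ from $x$ to $y$ defines a cycle of
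  Hamiltonian chords from $F_x$ to $F_y$, which acts invertibly on this
  complex. Its action is therefore at least about $b(H)$. This
  construction follows Abbondandolo and Schwarz \cite{AS}; see also
  Bro\'ci\'c and Cant \cite{BrC}.
\item[(iii)] A family of paths also defines a cycle of chords. It has no
  reason to act non-trivially on the complex of $L$. But the cap product
  with a cohomology class of the path space of $M$ sends it to the cycle
  of a single path, and does not increase the action. So the lower bound
  of (ii) holds for every non-zero homology class. This is a
  Lusternik--Schnirelmann argument in the manner of Floer \cite{Fl} and
  Hofer \cite{Ho}.
\end{description}
When $L$ is the zero section, Hamiltonians with $b(H)>0$ were studied by
Biran, Polterovich and Salamon \cite{BPS}. The passage from chords
between fibres to entropy is that of Paternain \cite{Pa}, Frauenfelder
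and Schlenk \cite{FS06}, and Macarini and Schlenk \cite{MS}.

Step (i) is carried out in Section~\ref{sec:floer}. The other two steps
and the proofs of the theorems occupy Section~\ref{sec:main}.

\section{Growth of path spaces}
\label{sec:growth}

This section collects the topological facts that we need. Homology has
coefficients in $\kk$ unless stated otherwise.

Let $\Omega_{x,y}$ be the space of continuous paths $[0,1]\rightarrow M$
from $x$ to $y$, and let $\Omega^l_{x,y}$ be the subspace of
$l$-Lipschitz paths. Then
$$\beta_{x,y}(l)=\rank\big(H_\star(\Omega^l_{x,y})\rightarrow
H_\star(\Omega_{x,y})\big).$$
If time is divided in the ratio $l:l'$, concatenation maps
$\Omega^l_{x,y}\times\Omega^{l'}_{y,z}$ to $\Omega^{l+l'}_{x,z}$. Adding
minimal geodesics at both ends of a path therefore gives
\begin{equation}
\label{eq:base}
\beta_{x',y'}\big(l+d(x,x')+d(y,y')\big)\geq\beta_{x,y}(l).
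\end{equation}
We fix a base point $x_0$ and write $\beta=\beta_{x_0,x_0}$.

\begin{defn}
The manifold $M$ has polynomial growth if $\beta$ is bounded by a
polynomial. It has exponential growth if the number
$$\mathfrak{h}(M)=\limsup_{l\rightarrow\infty}\frac{\log\beta(l)}{l}$$
is positive.
\end{defn}

Neither property depends on the metric or on the base point.\\

We will use the usual finite-dimensional models. Fix $\rho\in(0,1/2]$
smaller than a quarter of the injectivity radius. Given $x$ and $y$, let
$$P_m=\{\bq=(q_0,\dots,q_m)\in M^{m+1}\mid q_0=x,\ q_m=y,\
d(q_i,q_{i+1})<\rho\}.$$
This is an open subset of $M^{m-1}$. Let $\sigma_\bq$ be the broken
geodesic with $\sigma_\bq(i/m)=q_i$. We parametrize its segments with the
help of a fixed smooth function $[0,1]\rightarrow[0,1]$ which equals $0$
near $0$, equals $1$ near $1$, and has derivative in $[0,2]$. Then
$\sigma_\bq$ is smooth and has speed at most $2m\rho$. It depends
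smoothly on $\bq$ in a neighbourhood of the closure of $P_m$.

Define $j_m:P_m\rightarrow\Omega_{x,y}$ by $j_m(\bq)=\sigma_\bq$. For
$l<m\rho$, evaluation at the times $i/m$ defines
$e_m:\Omega^l_{x,y}\rightarrow P_m$. A path $\sigma$ and the path
$j_me_m(\sigma)$ are pointwise at distance less than $2\rho$, so $j_me_m$
is homotopic to the inclusion. Hence
\begin{equation}
\label{eq:model}
\beta_{x,y}(l)\leq\rank\,(j_m)_\star\qquad\text{for } l<m\rho.
\end{equation}

A simply connected space is \emph{rationally elliptic} if its total
rational homology and its total rational homotopy are both
finite-dimensional. If its homology vanishes above degree $n$, the sum of
its Betti numbers is then at most $2^n$ \cite[Section~32]{FHT}.

\begin{prop}[see \cite{Gr78,FHT,Pa,FS13}]
\label{prop:growth}
\ 
\begin{description}
\item[a)] If $\pi_1(M)$ is finite and $\tM$ is not rationally elliptic,
  then $M$ has exponential growth.
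\item[b)] If $M$ has polynomial growth and $\kk$ has characteristic zero,
  then $\tM$ is rationally elliptic.
\end{description}
\end{prop}

We derive this from classical results in the appendix.

\section{The Floer complexes}
\label{sec:floer}

In this section $L$ is monotone and contained in $\{r<R\}$, with
$R\geq 1$. Sections~\ref{sec:prelim} and~\ref{sec:transv} describe the
moduli spaces. In Sections~\ref{sec:fibre} and~\ref{sec:diag} we study
the complex of $L$ with a fibre. Section~\ref{sec:chordcpx} defines the
complex of chords between two fibres.

\subsection{Preliminary results}
\label{sec:prelim}

Hamiltonian vector fields are defined by $\omega(\,\cdot\,,X_G)=dG$, so
that $\lambda(X_r)=r$. A Hamiltonian $(G_t)_{t\in[0,1]}$ has \emph{slope}
$a\geq 0$ if $G_t-ar$ is a constant, independent of $t$, on
$\{r\geq R+1\}$. A \emph{chord} is an orbit
$\gamma:[0,1]\rightarrow\ctg M$ from $F_x$ to $F_y$. Its action is
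$$\cA(\gamma)=\int_0^1\gamma^\star\lambda-G_t(\gamma(t))\,dt.$$
Whenever chords are used, we assume that they are non-degenerate and
contained in $\{r<R+1\}$. They are then finite in number.

Fix a compatible almost complex structure $J_0$ which, on $\{r\geq R\}$,
is invariant under fibrewise dilations and satisfies
$dr\circ J_0=-\lambda$. All our almost complex structures on $\ctg M$ are
compatible with $\omega$ and equal to $J_0$ on $\{r\geq R+1\}$.

We treat all the moduli spaces at once. The data are the following.
\begin{itemize}
\item A closed disk $\Sigma$ with at least one boundary puncture, and
  with strip-like coordinates $(s,t)\in\rr_\pm\times[0,1]$ at each
  puncture. Every boundary component is labelled $F$ or $L$.
\item A smooth function $\theta:\Sigma\rightarrow[0,1]$. For the boundary
  orientation, it is non-decreasing on the $F$-components and
  non-increasing on the $L$-components. On an end between two
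  $F$-components, called a \emph{chord end}, $\theta=t$. On an end
  between an $F$-component and an $L$-component, called a \emph{point
  end}, $\theta$ is constant, equal to $0$ or $1$.
\item A Hamiltonian $G$ of slope $a$, and a smooth path $\sigma$ from $x$
  to $y$ in $M$ with $|\sigma'|\leq a$. If there are point ends, $x$ and
  $y$ are regular values of $f$.
\end{itemize}
We consider the maps $u:\Sigma\rightarrow\ctg M$ of finite energy such
that
\begin{equation}
\label{eq:floer}
\left\{\begin{array}{l}
(du-X_{G_\theta}\otimes d\theta-X_K)^{0,1}=0,\\[3pt]
u\in L\text{ on the $L$-components},\qquad
u\in F_{\sigma(\theta)}\text{ on the $F$-components}.
\end{array}\right.
\end{equation}
The almost complex structure $J$ depends on the point of $\Sigma$, and
only on $t$ on the ends. The term $K$ serves only to achieve
transversality. It is a small one-form with compact support in the
interior of $\Sigma$, whose values are functions supported in
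$\{r\leq R+1\}$. A solution converges to a chord at each chord end, and
to a point of $L\cap F_x$ or $L\cap F_y$ at each point end.

The energy is $E(u)=\frac12\int_\Sigma
|du-X_{G_\theta}\otimes d\theta-X_K|^2$. Where $K=0$, its integrand is
the two-form $d(u^\star\lambda-G_\theta(u)\,d\theta)$. We take $K$ so
small that its curvature contributes at most $1$. Stokes' formula then
gives
\begin{equation}
\label{eq:energy}
0\leq E(u)\leq\sum\cA(\gamma_+)-\sum\cA(\gamma_-)
+\int_{\partial\Sigma}\big(u^\star\lambda-G_\theta(u)\,d\theta\big)+1,
\end{equation}
where $\gamma_\pm$ are the limits at the chord ends where
$s\rightarrow\pm\infty$.

The condition $|\sigma'|\leq a$ allows us to use the integrated maximum
principle of Abouzaid and Seidel \cite[Lemma~7.2]{ASe} although the
fibres move.

\begin{lem}
\label{lem:max}
Every solution of (\ref{eq:floer}) takes its values in $\{r\leq R+1\}$.
\end{lem}

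\begin{proof}
Otherwise choose $r_0>R+1$, a regular value of $r\circ u$ and of its
restriction to $\partial\Sigma$, such that
$\Sigma'=\{r\circ u\geq r_0\}$ is not empty. This is a compact surface
with corners which does not meet the $L$-components. The energy of $u$ on
$\Sigma'$ is
$$\int_{\partial\Sigma'}u^\star\lambda-a\,r(u)\,d\theta.$$
On $\partial\Sigma'\cap\partial\Sigma$ we have $u=(\sigma(\theta),p)$.
The integrand there is
$(\langle p,\sigma'(\theta)\rangle-a|p|)\,d\theta\leq 0$.

The rest of $\partial\Sigma'$ is the non-empty level set
$\{r\circ u=r_0\}$. Let $j$ be the complex structure of $\Sigma$ and
$D=du-X_{G_\theta}\otimes d\theta$, so that $D=-J_0Dj$. On this level set
the integrand is
$$\lambda\circ D=-dr\circ D\circ j=-d(r\circ u)\circ j.$$
It is negative, because $j$ sends a positive tangent vector to a vector
pointing into $\Sigma'$. So the energy on $\Sigma'$ is negative, which is
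absurd.
\end{proof}

Five cases of (\ref{eq:floer}) will occur.
\begin{enumerate}
\item \emph{Holomorphic strips}: two point ends, $\theta$ constant.
\item \emph{Continuation strips}: two point ends, with $\theta=0$ on one
  and $\theta=1$ on the other.
\item \emph{Floer trajectories}: $\Sigma=\rr\times[0,1]$ and $\theta=t$,
  with two chord ends.
\item \emph{Caps}: a single end, which is a chord end with
  $s\rightarrow-\infty$.
\item \emph{Triangles}: a chord end with $s\rightarrow+\infty$ and two
  point ends. Here $\theta$ equals $0$ on one $F$-component and $1$ on
  the other.
\end{enumerate}
In cases 1 and 3 we take $K=0$ and $J$ independent of $s$.

\subsection{Transversality and compactness}
\label{sec:transv}

We use the standard analysis of Floer theory for exact and monotone
Lagrangian submanifolds \cite{Oh,Se}, in the following form.

For generic $J$ and $K$, the spaces of solutions are manifolds whose
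dimension is the Fredholm index. The same holds for finite-dimensional
families of data, after adding the number of parameters.

By Lemma~\ref{lem:max} and Gromov compactness, a sequence of solutions of
bounded energy has a subsequence which converges to a broken solution
with bubbles. Since $\ctg M$ and its fibres are exact, the only possible
bubbles are disks with boundary on $L$. Each of them lowers the index of
the rest of the configuration by at least $2$. They therefore do not
occur in moduli spaces of dimension at most one, with the usual
exception: a sequence of holomorphic strips of index $2$ may converge to
a constant strip with a disk of Maslov index $2$ attached.

The ends of the one-dimensional spaces are described by the gluing
theorem. If $\kk$ does not have characteristic $2$, the spin structures
orient all these spaces, compatibly with gluing \cite{FOOO,Se}. Indeed
$T F_{\sigma(\theta)}=\ctg_{\sigma(\theta)}M$, so the moving boundary
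conditions inherit a spin structure from $M$.

\subsection{The complex of a fibre}
\label{sec:fibre}

For a vector space $W$, let $W((T))$ be the space of Novikov series
$\sum w_iT^{s_i}$, where $w_i\in W$ and the real numbers $s_i$ increase
to $+\infty$. The valuation $\val$ of a series is the smallest exponent
with non-zero coefficient. For a regular value $x$ of $f$ and a local
system $V$, put
$$C(x)=C(x,V)=\bigoplus_{z\in L\cap F_x}V_z.$$
A \emph{morphism} from $C(x)$ to $C(y)$ is an element of
$\Hom(C(x),C(y))((T))$. If an endomorphism $\Xi$ has positive valuation,
then $\id-\Xi$ is invertible, by the geometric series.

Let $u$ be a holomorphic strip, a continuation strip or a triangle. Its
$L$-component, traversed against the boundary orientation, is a path
$\eta_u$ in $L$ from $L\cap F_x$ to $L\cap F_y$ (with $y=x$ for a
holomorphic strip). We count $u$ with the weight
$$\pm\,T^{-\int_{\eta_u}\lambda}\cdot
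(\text{parallel transport of $V$ along $\eta_u$}).$$
By (\ref{eq:energy}) and Lemma~\ref{lem:max}, an upper bound on the
exponent bounds the energy. Counts of rigid solutions are therefore
morphisms. For a holomorphic strip the exponent is the energy itself.

Holomorphic strips of index $1$ modulo translation define an endomorphism
$\partial$ of $C(x)$, which satisfies \cite{Oh,Ko}
$$\partial^2=\pm w(V)\,T^{2\tau}\id.$$
We say that $C(x)$ is \emph{contractible} if
$\id=\partial\mathsf{k}+\mathsf{k}\partial$ for some morphism
$\mathsf{k}$.

\begin{lem}
\label{lem:curv}
If $w(V)\neq 0$, then $C(x)$ is contractible.
\end{lem}

\begin{proof}
In this case $N_L=2$. For a strip $u$ with boundary on $F_x$ and $L$, the
loop $f\circ\eta_u$ is contractible. A loop in $L$ made of such paths and
their inverses thus bounds a disk in $\ctg M$, and has even Maslov index.
Hence $C(x)$ has a $\zz/2$-grading for which $\partial$ is odd. Take
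$\mathsf{k}=\partial^{-1}$ on the even part and $\mathsf{k}=0$ on the odd
part.
\end{proof}

Suppose now that $w(V)=0$. Rigid continuation strips define a chain map
$\Phi_\sigma:C(x)\rightarrow C(y)$.

\begin{lem}
\label{lem:cont}
\ 
\begin{description}
\item[(i)] Up to chain homotopy, $\Phi_\sigma$ depends only on the class
  $g\in\pi_0(\Omega_{x,y})$ of $\sigma$. We denote it by $\Phi_g$.
\item[(ii)] If $g$ contains a smooth path of speed at most $a$, there is
  a chain map $\Psi:C(y)\rightarrow C(x)$ such that $\Psi\Phi_g$ is
  homotopic to the identity and
  $$\val\Psi\geq -aR-1.$$
\end{description}
\end{lem}

\begin{proof}
(i) The conditions on $\theta$ and $G$ are convex. After increasing the
slopes, any homotopy of $\sigma$ respects the bound on the speed. So two
choices of data are joined by a path of data, and the corresponding
parametrized moduli space gives the chain homotopy.

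(ii) Let $\bar r$ be a smooth function on $\ctg M$ such that
$r\leq\bar r\leq R$ on $\{r\leq R\}$ and $\bar r=r$ elsewhere. Let $\Psi$
be the continuation map for the reversed path and $G=a\bar r$. In
(\ref{eq:energy}) the $F$-component contributes at most $0$, and the
$L$-component contributes at most $-\int_{\eta_u}\lambda+aR$. This gives
the bound on the valuation.

By gluing, $\Psi\Phi_g$ is homotopic to the continuation map of a
contractible loop. By (i), this can be computed with the constant path,
$G=0$, $K=0$ and $J$ independent of $s$. The rigid solutions are then the
constant ones, and the map is the identity.
\end{proof}

\subsection{Non-vanishing of the complex of a fibre}
\label{sec:diag}

\begin{prop}
\label{prop:fibre}
If $L$ is essential, there is a local system $V$ with $w(V)=0$ such that,
for every regular value $x$ of $f$, the complex $C(x,V)$ is not
contractible.
\end{prop}

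The proof takes place in
$\hX=(\ctg M\times\ctg M,(-\omega)\oplus\omega)$. Choose a Morse function
$h$ on $M$ whose critical points are regular values of $f$. Put
$$\hL=L\times L,\qquad
\hF=\bigcup_{c\in\mathrm{Crit}(h)}F_c\times F_c,\qquad
Q_S=\{r\leq S\}\times\{r\leq S\}.$$
Choose $(J_t)$ regular for the holomorphic strips of all the pairs
$(F_c,L)$, and set $\hJ_t=(-J_t)\oplus J_t$.

\begin{lem}
\label{lem:diag}
For every $S$, a compactly supported Hamiltonian isotopy of $\hX$ takes
the diagonal to a submanifold $\Gamma$ with
$\Gamma\cap Q_S=\hF\cap Q_S$.
\end{lem}

\begin{proof}
For $k>0$, the map $(q,p)\mapsto(q,p+k\,d_qh)$ is Hamiltonian. Cut off
its Hamiltonian far enough away to leave the map unchanged on
$\{r\leq S+1\}$, and let $\Gamma_k$ be the graph of the result.

On $\Gamma_k\cap Q_{S+1}$ we have $|d_qh|\leq 2(S+1)/k$. For large $k$,
this set therefore lies over small neighbourhoods of the critical points.
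In coordinates centred at a critical point $c$, the map $q\mapsto d_qh$
is a local diffeomorphism, and $\Gamma_k$ is given by
$$q_1=q_2=(dh)^{-1}\big((p_2-p_1)/k\big).$$
These equations describe the graph of a closed one-form over a large ball
of $F_c\times F_c$. This form tends to zero with all its derivatives as
$k\rightarrow\infty$. Its primitive, a function of $(p_1,p_2)$, generates
up to sign an isotopy which moves the graph onto $F_c\times F_c$. Cut off
these primitives by fixed functions equal to $1$ near $\hF\cap Q_S$. For
large $k$ we get a $C^1$-small Hamiltonian isotopy which takes $\Gamma_k$
to the required $\Gamma$.
\end{proof}

\begin{lem}
\label{lem:conf}
For every $E$ there is $S>R$ with the following property. Suppose that a
Lagrangian submanifold $\Gamma$ and a family of almost complex structures
agree with $\hF$ and $\hJ_t$ on $Q_S$. Then every holomorphic strip of
energy at most $E$ with boundary on $\Gamma$ and $\hL$ lies in the
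interior of $Q_S$.
\end{lem}

\begin{proof}
Extend $\hJ_t$ to all real $t$. The graph of such a strip $u$ is a
holomorphic curve in $\rr^2\times\hX$, with boundary on the Lagrangian
submanifolds $\rr\times\{0\}\times\Gamma$ and $\rr\times\{1\}\times\hL$.
Inside $\rr^2\times Q_S$ the geometry is that defined by $\hJ_t$, $\hF$
and $\hL$. It is bounded independently of $S$, because $J_0$ and the
fibres are conical.

The monotonicity lemma \cite{Si} then provides $\epsilon\in(0,1)$ and
$\epsilon'>0$, independent of $S$, such that every ball of radius
$\epsilon$ centred on the graph and contained in $\rr^2\times Q_S$
contains a part of the graph of area at least $\epsilon'$.

If $u$ leaves the interior of $Q_S$, some segment $u(s_0,\cdot)$ joins
$\hL$ to $\partial Q_S$. We can centre disjoint balls of this kind on the
graph of that segment, in a number which tends to infinity with $S$. They
all lie over $\{|s-s_0|\leq 1\}$, where the graph has area at most $E+2$.
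This is impossible for large $S$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fibre}]
Let $HF(L;V,V')\neq 0$. It suffices to find one critical point $c$ for
which $C(c,V)$ is not contractible. Indeed Lemma~\ref{lem:curv} then
gives $w(V)=0$, and Lemma~\ref{lem:cont} shows that $C(c,V)$ is a
homotopy retract of every $C(x,V)$. So assume that all the $C(c,V)$ are
contractible.

Give $\hL$ the local system with fibre $\Hom(V_z,V'_{z'})$ at $(z,z')$.
Its count of disks of Maslov index $2$ is $w(V')-w(V)=0$. A
$\hJ_t$-holomorphic strip for $(\hF,\hL)$ is a pair of strips for some
$(F_c,L)$, the first one being read backwards. If it has index $1$, one
of the two is constant. The Floer complex of $(\hF,\hL)$, with each strip
$u$ weighted by $T^{E(u)}$, is thus
$$\bigoplus_c\Hom\big(C(c,V),C(c,V')\big)((T)),\qquad
\widehat\partial_0(\phi)=\partial\phi\pm\phi\,\partial.$$
Composition with the contractions of the $C(c,V)$ gives an operator
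$\mathsf{k}$ with
$\widehat\partial_0\mathsf{k}+\mathsf{k}\widehat\partial_0=\id$. Choose
$E>-\val\mathsf{k}$, then $S$ by Lemma~\ref{lem:conf}, then $\Gamma$ by
Lemma~\ref{lem:diag}.

The Floer complex of $(\Gamma,\hL)$ has the same generators. The strips
contained in $Q_S$ are already regular. We make the others regular by a
compactly supported perturbation of $\hJ_t$ outside $Q_S$. Strips of
bounded energy stay in a compact set, by the argument of
Lemma~\ref{lem:conf}, since $\Gamma$ is the diagonal at infinity. Let
$\widehat\partial$ be the resulting differential. By Hamiltonian
invariance and the usual folding of strips along the diagonal \cite{WW},
its homology is $HF(L;V,V')$ with Novikov coefficients. This is non-zero.

By Lemma~\ref{lem:conf}, the pairs $(\Gamma,\hL)$ and $(\hF,\hL)$ have
the same strips of energy at most $E$. Hence
$\val(\widehat\partial-\widehat\partial_0)\geq E$, and
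$$\val\big(\widehat\partial\,\mathsf{k}+\mathsf{k}\,\widehat\partial
-\id\big)>0.$$
So the null-homotopic chain map
$\widehat\partial\,\mathsf{k}+\mathsf{k}\,\widehat\partial$ is
invertible, and the homology of $\widehat\partial$ is zero. This is a
contradiction.
\end{proof}

\begin{rem}
\label{rem:deg}
From now on, the hypothesis that $L$ is essential is used only through
the conclusion of Proposition~\ref{prop:fibre}. This conclusion also
holds, with $V=\kk$, when the degree of $f$ is non-zero in $\kk$. Indeed
this degree is, up to sign, the Euler characteristic of $C(x)$, which
vanishes in $\kk$ if $w(V)\neq0$ or if $C(x)$ is contractible.
\end{rem}

We recover the following analogue of a theorem of Lalonde and Sikorav
\cite{LS}; see \cite{Ga} for the case $N_L\geq n+1$.

\begin{cor}
\label{cor:index}
If $L$ is essential, $f_\star\pi_1(L)$ has finite index in $\pi_1(M)$.
\end{cor}

\begin{proof}
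Fix a regular value $x$. For $g\in\pi_1(M,x)$, the map $\Phi_g$ is not
zero, by Lemma~\ref{lem:cont} and Proposition~\ref{prop:fibre}. So there
is a continuation strip $u$, and $f\circ\eta_u$ represents $g$. The
projections of the paths in $L$ between two given points $z,z'$ of the
finite set $L\cap F_x$ form a coset of $f_\star\pi_1(L,z)$. Thus finitely
many such cosets cover $\pi_1(M,x)$. By Neumann's lemma \cite{Ne}, one of
the corresponding subgroups has finite index.
\end{proof}

\subsection{The complex of chords}
\label{sec:chordcpx}

Fix regular values $x$ and $y$ of $f$, an integer $m$, and a Hamiltonian
$G$ of slope $a\geq 2m\rho$. Let $CF(G)$ be the $\kk$-vector space
spanned by the chords from $F_x$ to $F_y$. A Floer trajectory is said to
go from its limit at $+\infty$ to its limit at $-\infty$. The action does
not increase in this direction. The trajectories of index $1$ define the
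differential of $CF(G)$.

The tangent bundle of $\ctg M$ is the complexification of its vertical
subbundle, and the boundary conditions of a cap are vertical. So the
index of a cap depends only on its limit $\gamma$; we denote it by
$-|\gamma|$. A trajectory from $\gamma$ to $\gamma'$ then has index
$|\gamma|-|\gamma'|$.

Every path $\sigma_\bq$, $\bq\in P_m$, has speed at most $a$. We fix
generic data on the domain of the caps, and put
$$\cM(\gamma)=\{(\bq,u)\mid\bq\in P_m,\ u\text{ is a cap for }
\sigma_\bq\text{ with limit }\gamma\}.$$
This is a manifold of dimension $\dim P_m-|\gamma|$. If $(\bq,u)$ belongs
to it, the paths $\pi\circ\gamma$ and $\sigma_\bq$ are homotopic. Almost
every $\bq$ is a regular value of all the projections
$\cM(\gamma)\rightarrow P_m$. For such a $\bq$, counting caps gives a
cycle
$$\varepsilon_\bq=\sum_{|\gamma|=0}
\#\{u\mid(\bq,u)\in\cM(\gamma)\}\;\gamma\ \in\ CF(G).$$

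\begin{defn}
A point cycle is a finite sum $\sum c_i\,\varepsilon_{\bq_i}$, with
$c_i\in\kk$, such that the paths $\sigma_{\bq_i}$ are all homotopic and
$\sum c_i\neq 0$.
\end{defn}

\section{Floer homology and the growth of path spaces}
\label{sec:main}

We keep the notation of Section~\ref{sec:chordcpx}. We first use $L$ to
bound the action of the point cycles from below. We then turn this bound
into a count of chords, by an argument in which $L$ plays no part.

\subsection{The action of the point cycles}

\begin{prop}
\label{prop:action}
Assume that $L$ is essential. Every cycle of $CF(G)$ which is homologous
to a point cycle contains a chord of action at least $b(G)-aR-2$.
\end{prop}

\begin{proof}
Take $V$ as in Proposition~\ref{prop:fibre}. For a chord $\gamma$, let
$\Theta(\gamma):C(x)\rightarrow C(y)$ be the morphism which counts the
rigid triangles with limit $\gamma$. The one-dimensional spaces of
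triangles show that
$$\Theta:CF(G)\longrightarrow\Hom(C(x),C(y))((T))$$
is a chain map. The result of gluing a triangle to a cap for $\sigma_\bq$
is a continuation strip for $\sigma_\bq$. Hence $\Theta(\varepsilon_\bq)$
is homotopic to $\Phi_g$, where $g$ is the class of $\sigma_\bq$.

We apply (\ref{eq:energy}) to a triangle $u$. Its $F$-components
contribute nothing, since $\theta$ is constant on them and $\lambda$
vanishes on the fibres. On its $L$-component, $\theta$ decreases from $1$
to $0$. So
$$0\leq\cA(\gamma)-\int_{\eta_u}\lambda+\int_0^1\max_LG_t\,dt+1,$$
and consequently
\begin{equation}
\label{eq:val}
\val\Theta(\gamma)\geq b(G)-\cA(\gamma)-1.
\end{equation}

Let $\xi$ be homologous to a point cycle $\sum c_i\,\varepsilon_{\bq_i}$
whose paths are in the class~$g$. We may assume that $\sum c_i=1$. Let
$\Psi$ be given by Lemma~\ref{lem:cont}~(ii). Then $\Psi\,\Theta(\xi)$ is
homotopic to the identity of $C(x)$.

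Suppose that all the chords of $\xi$ have action less than $b(G)-aR-2$.
By (\ref{eq:val}) and the bound on $\val\Psi$, the morphism
$\Psi\,\Theta(\xi)$ has positive valuation. The chain map
$\id-\Psi\,\Theta(\xi)$ is then both invertible and null-homotopic. So
$C(x)$ is contractible, contrary to the choice of $V$.
\end{proof}

\subsection{From point cycles to all homology classes}

\begin{prop}
\label{prop:LS}
Let $\kappa\in\rr$. Assume that every cycle homologous to a point cycle
contains a chord of action greater than $\kappa$. Then the number of
chords of action greater than $\kappa$ is at least the rank of
$$(j_m)_\star:H_\star(P_m)\longrightarrow H_\star(\Omega_{x,y}).$$
\end{prop}

\begin{proof}
Fix a degree $d$ and a component $g$ of $\Omega_{x,y}$. Let
$A_1,\dots,A_N$ be smooth singular $d$-cycles in $j_m^{-1}(g)$ whose
images in $H_d(\Omega_{x,y})$ are linearly independent. Let $\mathcal{P}$
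be the set of chords $\gamma$ with $|\gamma|=d$ and
$\pi\circ\gamma\in g$. The sets $\mathcal{P}$ attached to different pairs
$(d,g)$ are disjoint. It is therefore enough to show that at least $N$
elements of $\mathcal{P}$ have action greater than $\kappa$.\\

\noindent
\textit{Step 1: the evaluation maps.}
Let $\Sigma$ be the domain of the caps, with end
$(-\infty,0]\times[0,1]$. Choose a smooth family of arcs
$\delta_s:[0,1]\rightarrow\Sigma$, $s\geq 0$, such that:
\begin{itemize}
\item the ends of $\delta_s$ lie on $\partial\Sigma$, with
  $\theta(\delta_s(0))=0$ and $\theta(\delta_s(1))=1$;
\item $\delta_0$ is contained in $\partial\Sigma$;
\item $\delta_s(t)=(-s,t)$ for $s\geq 1$.
\end{itemize}
For a cap $u$ and a Floer trajectory $v$, the paths
$\pi\circ u\circ\delta_s$ and $\pi\circ v(0,\cdot)$ go from $x$ to $y$.

By (\ref{eq:energy}) and Lemma~\ref{lem:max}, the trajectories and the
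caps, for all $\bq\in P_m$, have uniformly bounded energies and images.
They have no boundary on $L$, so no bubbling can occur, and their
derivatives are uniformly bounded. Hence there is $l'$ such that all the
paths above, and all the paths $\sigma_\bq\circ\theta\circ\delta_0$, are
$l'$-Lipschitz. Choose $m'$ with $m'\rho>l'$ and put
$$\ev_s(u)=e_{m'}(\pi\circ u\circ\delta_s),\qquad
\ev(v)=e_{m'}(\pi\circ v(0,\cdot)).$$
These maps are smooth and take their values in a compact subset of
$P_{m'}$.

For $(\bq,u)\in\cM(\gamma)$, the boundary condition gives
$$\ev_0(u)=\iota(\bq),\qquad\text{where }
\iota(\bq)=e_{m'}(\sigma_\bq\circ\theta\circ\delta_0).$$
The map $\theta\circ\delta_0$ of $[0,1]$ to itself fixes both ends. So
$j_{m'}\circ\iota$ is homotopic to $j_m$.

Choose $\alpha_1,\dots,\alpha_N\in H^d(\Omega_{x,y})$ such that
$\langle\alpha_i,(j_m)_\star A_j\rangle$ is $1$ for $i=j$ and $0$
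otherwise. The manifold $P_{m'}$ is $\kk$-oriented. Let $Z_i$ be a
locally finite smooth cycle of codimension $d$ in $P_{m'}$ which is
Poincar\'e dual to $j_{m'}^\star\alpha_i$. Then
\begin{equation}
\label{eq:dual}
\iota_\star A_j\cdot Z_i=\left\{\begin{array}{ll}
1&\text{if }i=j,\\ 0&\text{otherwise.}\end{array}\right.
\end{equation}
We move first the $A_j$ and then the $Z_i$ by generic isotopies. By
Sard's theorem, their simplices and all the faces of these are then
transverse to the countably many projections and evaluation maps used
below. Moreover $\varepsilon_\bq$ is defined at the finitely many points
$\bq$ of $A_j$ with $\iota(\bq)\in Z_i$. Solutions constrained by $A_j$
or $Z_i$ are counted simplex by simplex, with the coefficients of the
simplices.\\

\noindent
\textit{Step 2: a cobordism.}
For $\gamma\in\mathcal{P}$, define
\begin{align*}
\nu_j(\gamma)&=\#\{(\bq,u)\in\cM(\gamma)\mid\bq\in A_j\},\\
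Z_i\frown\gamma&=\sum_{|\gamma'|=0}
\#\{v\text{ from $\gamma$ to $\gamma'$}\mid\ev(v)\in Z_i\}\;\gamma'.
\end{align*}
Here the trajectories $v$ are not taken modulo translation, and they are
constant if $d=0$. Both counts are over zero-dimensional spaces. These
are compact, since the constrained piece of a broken configuration would
lie in a space of negative dimension. The chords of $Z_i\frown\gamma$
have action at most $\cA(\gamma)$.

For $|\gamma'|=0$, consider the one-dimensional space
$$\cN_{ij}(\gamma')=\{(s,\bq,u)\mid s\geq 0,\ (\bq,u)\in\cM(\gamma'),\
\bq\in A_j,\ \ev_s(u)\in Z_i\}.$$
Its boundary points and its ends are of four kinds.
\begin{description}
\item[a)] Points over a face of a simplex of $A_j$ or of $Z_i$. They
  cancel, because $A_j$ and $Z_i$ are cycles.
\item[b)] Points with $s=0$. The last condition is then
  $\iota(\bq)\in Z_i$, which does not involve $u$. These points give the
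  coefficient of $\gamma'$ in a linear combination $\varepsilon_{ij}$ of
  cycles $\varepsilon_\bq$ with $\sigma_\bq\in g$. The sum of the
  coefficients of this combination is $\iota_\star A_j\cdot Z_i$.
\item[c)] Ends where $s$ stays bounded. The limit consists of a
  constrained cap, with limit $\gamma''$, followed by non-constant
  trajectories. The cap lies in a space of dimension $1-|\gamma''|$. So
  $|\gamma''|=1$ and there is a single trajectory, of index $1$. These
  ends give the coefficient of $\gamma'$ in a boundary of $CF(G)$.
\item[d)] Ends where $s\rightarrow\infty$. The limit consists of a cap
  over $A_j$, with limit $\gamma$, followed by trajectories. One of
  these, possibly constant, is the limit of the translates
  $u(\cdot-s,\cdot)$ and is mapped into $Z_i$ by $\ev$. By
  transversality, $|\gamma|\leq d$ and this trajectory has index at least
  $d$. Any other trajectory would have index at least $1$. The indices
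  add up to $|\gamma|$, so $\gamma\in\mathcal{P}$ and there is no other
  trajectory. By gluing, each such pair is exactly one end.
\end{description}
Summing over $\gamma'$, we obtain
\begin{equation}
\label{eq:cap}
\sum_{\gamma\in\mathcal{P}}\nu_j(\gamma)\;Z_i\frown\gamma
=\pm\,\varepsilon_{ij}+\text{a boundary},
\end{equation}
with a sign which does not depend on $i$ and $j$.\\

\noindent
\textit{Step 3: conclusion.}
Suppose that fewer than $N$ elements of $\mathcal{P}$ have action greater
than $\kappa$. Then there is a non-zero vector $(c_1,\dots,c_N)$ such
that $\sum_jc_j\nu_j(\gamma)=0$ for each of them. Choose $i$ with
$c_i\neq 0$. By (\ref{eq:dual}), the cycle $\sum_jc_j\varepsilon_{ij}$ is
a point cycle, the sum of its coefficients being $c_i$. By
(\ref{eq:cap}), it is homologous to
$$\pm\sum_{\gamma\in\mathcal{P},\ \cA(\gamma)\leq\kappa}
\Big(\sum_jc_j\nu_j(\gamma)\Big)\;Z_i\frown\gamma.$$
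This cycle contains no chord of action greater than $\kappa$, contrary to
the hypothesis.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:chords}, \ref{thm:entropy}
and~\ref{thm:tori}}

\noindent
\textit{\textbf{Proof of Theorem~\ref{thm:chords}.}}
Since $x\neq y$, the points of $\varphi_H(F_x)\cap F_y$ lie in the
support of $H$. Their number does not change under a small perturbation
of $x$ and $y$. By (\ref{eq:base}), after a small increase of $l$ we may
therefore assume that $x$ and $y$ are regular values of $f$, and that
they are not conjugate along any geodesic.

Choose $m$ with $l<m\rho\leq l+\frac12$. Choose $a\in(2l+1,2l+2)$ which
is not the length of a geodesic from $x$ to $y$. Then $a\geq 2m\rho$. Let
$\zeta$ be a smooth function with $\zeta=0$ on $[0,R]$, $\zeta''>0$ on
$(R,R+1)$ and $\zeta'=a$ on $[R+1,\infty)$. The Hamiltonian
$$G_t=H_t+\zeta(r)$$
has slope $a$, and $b(G)=b(H)$. Its chords are of two types.
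\begin{itemize}
\item The chords in $\{r<R\}$ correspond to the points of
  $\varphi_H(F_x)\cap F_y$.
\item The others lie on levels $r\in(R,R+1)$ and project to geodesics of
  length $\zeta'(r)$. They are non-degenerate, since $\zeta''>0$ and $x$
  and $y$ are not conjugate. Their action is
  $r\zeta'(r)-\zeta(r)\leq a(R+1)$.
\end{itemize}
Put $\kappa=a(R+1)$. As $R\geq 1$, we have
$$\kappa+aR+2\leq 6R(l+1)+2\leq 8R(l+1)<b(G).$$
So Proposition~\ref{prop:action} gives the hypothesis of
Proposition~\ref{prop:LS}. By (\ref{eq:model}), there are at least
$\beta_{x,y}(l)$ chords of action greater than $\kappa$. They are all of
the first type.\hfill\qedsymbol\\

\noindent
\textit{\textbf{Proof of Theorem~\ref{thm:entropy}.}}
Let $b(H)>0$, and choose $R$ as in Theorem~\ref{thm:chords}. After a
reparametrization of time, which changes neither $\varphi_H$ nor $b(H)$,
we can concatenate $H$ with itself. So $\varphi_H^k$ is generated by a
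Hamiltonian $H^{(k)}$, supported in $\{r<R\}$, with
$b(H^{(k)})=k\,b(H)$.

Give $\ctg M$ a metric for which $\pi$ is $1$-Lipschitz. Fix $x$ and let
$D_x=F_x\cap\{r\leq R\}$. By Sard's theorem, $\varphi_H^k(F_x)$ is
transverse to $F_y$ for almost every $y$. The area formula,
Theorem~\ref{thm:chords} and (\ref{eq:base}) give, for large $k$,
\begin{equation}
\label{eq:vol}
\begin{aligned}
\vol\big(\varphi_H^k(D_x)\big)
&\geq\int_M\#\big(\varphi_H^k(D_x)\cap F_y\big)\,dy\\
&\geq\vol(M)\;\beta\Big(\frac{k\,b(H)}{8R}-2-2\diam M\Big).
\end{aligned}
\end{equation}
By Yomdin's theorem \cite{Yo}, the topological entropy of a $C^\infty$
map is at least the exponential growth rate of the volume of the iterates
of a compact submanifold. Since $\beta$ is non-decreasing, we obtain
\begin{equation}
\label{eq:ent}
\htop(\varphi_H)\geq\frac{b(H)}{8R}\;\mathfrak{h}(M).
\end{equation}
This proves the first assertion of (i).

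Now take a Riemannian metric on $L$, with geodesic flow $(\psi^t)$ on the
unit cotangent bundle $S^\ast L$. By Weinstein's theorem, a neighbourhood
of $L$ in $\ctg M$ is symplectomorphic to
$\{|p|<\epsilon\}\subset\ctg L$ for some $\epsilon>0$. Let
$H=\chi(|p|)$ on this neighbourhood and $H=0$ elsewhere, where $\chi=-1$
near $0$ and $\chi=0$ near $\epsilon$. Then $b(H)=1$. The map $\varphi_H$
is the identity outside a compact subset of
$(0,\epsilon)\times S^\ast L$, where
\begin{equation}
\label{eq:twist}
\varphi_H^k(s,v)=\big(s,\psi^{k\chi'(s)}(v)\big).
\end{equation}
An ergodic measure of $\varphi_H$ is carried by a fixed point or by a
level of $s$. So the variational principle gives
$\htop(\varphi_H)=\max|\chi'|\cdot\htop(\psi^1)$. Together with
(\ref{eq:ent}), this completes the proof of (i).

If $\|d\psi^t\|$ grows polynomially in $|t|$, then by (\ref{eq:twist})
$\|d\varphi_H^k\|$ grows polynomially in $k$. So does the left-hand side
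of (\ref{eq:vol}), which proves (ii).\hfill\qedsymbol\\

\noindent
\textit{\textbf{Proof of Theorem~\ref{thm:tori}.}}
By Corollary~\ref{cor:index}, the abelian group $f_\star\pi_1(L)$ has
finite index in $\pi_1(M)$. Apply the previous proof to a flat metric on
$L$. The map $\varphi_H^k$ then has the form
$(q,p)\mapsto(q+k\,\partial_pH,p)$ near $L$. So $\|d\varphi_H^k\|=O(k)$
and $\vol(\varphi_H^k(D_x))=O(k^n)$. By (\ref{eq:vol}) and
(\ref{eq:base}), this proves (i). Assertion (ii) follows from
Proposition~\ref{prop:growth}.\hfill\qedsymbol\\

\noindent
\textit{\textbf{Proof of Corollary~\ref{cor:local}.}}
By Theorem~\ref{thm:entropy}~(i), $L$ is not essential. The assertions on
the potential and on $N_L$ follow from Remarks~\ref{rem:ess}, and the
assertion on the degree from Remark~\ref{rem:deg}.\hfill\qedsymbol

\section*{Appendix: Proof of Proposition~\ref{prop:growth}}

We write $\Omega^l=\Omega^l_{x_0,x_0}$ and
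$\mathfrak{g}=\pi_\star(\Omega\tM)\otimes\qq$. By the Milnor--Moore
theorem, $H_\star(\Omega\tM;\qq)$ is the enveloping algebra of the graded
Lie algebra $\mathfrak{g}$.

\begin{description}
\item[a)] Gromov \cite{Gr78} proved that, for a closed simply connected
  manifold, there is a constant $C$ such that the homology of the loop
  space in degrees at most $k$ is carried by $\Omega^{Ck}$ (see also
  \cite[Chapter~5]{Pa}). Applied to $\tM$, this gives
  $$\beta(Ck)\geq\sum_{i\leq k}\dim H_i(\Omega\tM;\kk)
  \geq\sum_{i\leq k}\dim H_i(\Omega\tM;\qq)
  \geq\sum_{i\leq k}\dim\mathfrak{g}_i.$$
  The last sum grows exponentially unless $\tM$ is rationally elliptic
  \cite[Section~33]{FHT}.

\item[b)] A word of length $j$ in fixed generators of $\pi_1(M)$ is
  represented in $\Omega^{Cj}$. So $\pi_1(M)$ has polynomial growth, and
  it is virtually nilpotent by \cite{Gr81}. In particular the ring
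  $\qq[\pi_1(M)]$ is noetherian.

  We first show that each $\pi_k(M)\otimes\qq$, $k\geq 2$, is
  finite-dimensional, by the method of \cite{FS13}. Otherwise let $k$ be
  the first degree for which $W=\pi_k(M)\otimes\qq$ is not. The
  $(k-1)$-st Postnikov stage of $\tM$ has finite rational Betti numbers.
  So the Hurewicz map $W\rightarrow H_k(\tM;\qq)$ has finite-dimensional
  kernel. Its target is a finitely generated module over the noetherian
  ring $\qq[\pi_1(M)]$, and hence $W$ is finitely generated too.

  Let $W_j$ be the span of the images of a finite generating set under
  the words of length at most $j$. These finite-dimensional spaces
  increase strictly, since otherwise one of them would be a submodule
  containing the generators. We thus find linearly independent elements
  $v_1,v_2,\dots$ of $\mathfrak{g}_{k-1}$ such that $v_j$ is the
  conjugate of a generator by a word of length at most $j$. Then $v_j$ is
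  represented by a sphere in $\Omega^{C'j}$. By the
  Poincar\'e--Birkhoff--Witt theorem, the $2^j$ products
  $v_{i_1}\cdots v_{i_s}$ with $i_1<\dots<i_s\leq j$ are linearly
  independent. They are carried by $\Omega^{C'j^2}$. So
  $\beta(C'j^2)\geq 2^j$, which contradicts polynomial growth. It follows
  that $H_\star(\tM;\qq)$ is finite-dimensional.

  Next, suppose that $\mathfrak{g}$ contains $s$ linearly independent
  homogeneous elements of even degree. Their ordered monomials with all
  exponents less than $j$ show that $\beta(C''j)\geq j^s$, for some
  constant $C''$ and all $j$. So $s$ is bounded, and the even part of
  $\mathfrak{g}$ is finite-dimensional. For large $k$, the ideal
  $\mathfrak{g}_{\geq k}$ is therefore concentrated in odd degrees, and
  so it is abelian. But for a simply connected space with
  finite-dimensional rational homology, every solvable ideal of
  $\mathfrak{g}$ is finite-dimensional \cite{FHJLT}. Hence $\mathfrak{g}$
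  is finite-dimensional.
\end{description}

\end{document}
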